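# Two-phase singularities of the vectorial Bernoulli problem: uniqueness of blow-ups, $C^1$ structure and sharp rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caffarelli, Shahgholian and Yeressian described the free boundary of vector-valued minimizers of $\int|\nabla U|^2+Q^2\chi_{\{U\ne0\}}$ with nonnegative components. Without the sign condition there is also a two-phase singular set. It was known to be rectifiable, with unique blow-ups $\mathcal H^{n-1}$-almost everywhere. We prove that the blow-up is unique at every point of this set and depends continuously on the point, and that the set is locally contained in a $C^{1,\log}$ manifold. We also obtain a rate of convergence for each stratum, and give examples showing that the resulting decay estimate for the zero set is sharp.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$, $m\geq1$, and let $Q\in C^{0,\alpha}_{loc}(\Omega)$ be positive, $0<\alpha\le1$. We call $U=(u_1,\dots,u_m)\in H^1_{loc}(\Omega;\mathbb R^m)$ a *minimizer* if in every ball $B'\Subset\Omega$ it minimizes
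$$\int_{B'}\big(|\nabla U|^2+Q^2\chi_{\{U\ne0\}}\big)$$
among maps with the same boundary values. No sign condition is imposed. Put
$$K=\{U=0\},\qquad F=\Omega\cap\partial\{U\neq0\},\qquad \Sigma=\{x\in K:\ |K\cap B_r(x)|=o(r^n)\}\subset F.$$
The set $\Sigma$ is the *two-phase singular set*, often written $\mathrm{Sing}_2$. For an $m\times n$ matrix $A$, let $\sigma_1(A)\ge\dots\ge\sigma_n(A)$ be the eigenvalues of $(A^TA)^{1/2}$. We write $|A|$ for the Euclidean norm and $\|A\|_*=\sum\sigma_i(A)$.

### Known results

The main theorem of [CSY] (Theorem 8 of the arXiv version) assumes $u_i\ge0$ for all $i$. It states that $F$ is a $C^{1,\alpha'}$ hypersurface outside a closed set. That set is empty if $n<k^*$, discrete if $n=k^*$, and of dimension at most $n-k^*$ if $n>k^*$. Here $k^*$ is the critical dimension of the scalar problem. The recent preprint [O] shows $k^*=7$; we do not use this.

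Taking positive parts of a competitor does not increase the energy. So the minimizers of [CSY] are locally minimizers in our sense, and for them $\Sigma=\emptyset$.

Without the sign condition, the best results are the following (for constant $Q$).

* The conclusion of [CSY] holds on $F\setminus\Sigma$, and blow-ups at points of $\Sigma$ are linear: Kriventsov–Lin [KL], Mazzoleni–Terracini–Velichkov [MTV].
* The rank strata of $\Sigma$ are rectifiable, and the blow-up is unique at $\mathcal H^{n-1}$-almost every point of $\Sigma$: De Philippis–Engelstein–Spolaor–Velichkov [DESV].
* A nonzero linear map $Ax$ is a minimizer exactly when $\|A\|_*\ge Q$: Siclari–Velichkov [SV1, SV2].
* Uniqueness at every point of $\Sigma$ is known for $n=2$ [SpV] and for $m=1$ [DSV].

In [SV2] the structure of $\Sigma$ is called the main open problem on the regularity of $F$.

### New results

**Theorem 1.** Let $U$ be a minimizer. Then $\Sigma$ is closed in $\Omega$, and the following hold.

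(a) Near each point of $F\setminus\Sigma$, all components of $U$ are nonnegative in a suitable orthonormal basis of $\mathbb R^m$. Hence the conclusion of [CSY] holds on $F\setminus\Sigma$.

(b) $U$ is differentiable at **every** $x_0\in\Sigma$, with derivative $A(x_0)\neq0$. There is $\beta=\beta(n)>0$ such that, locally uniformly for $x_0,y_0\in\Sigma$ and $x\in\Omega$ close to each other,
$$|U(x)-A(x_0)(x-x_0)|\le\frac{C|x-x_0|}{|\log|x-x_0||^{\beta}},\qquad |A(x_0)-A(y_0)|\le\frac{C}{|\log|x_0-y_0||^{\beta}}.$$

(c) $\|A(x_0)\|_*\ge Q(x_0)$. If the inequality is strict, then $U$ is harmonic near $x_0$.

(d) If $A(x_0)$ has rank $k$, then near $x_0$ the whole set $\Sigma$ lies in one $(n-k)$-dimensional $C^1$ manifold, whose tangent planes have modulus of continuity $C|\log r|^{-\beta}$.

Let $\Sigma^k=\{x\in\Sigma:\operatorname{rank}A(x)=k\}$. By (b), points of $\Sigma^n$ are isolated in $K$. For the other strata set
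$$\omega_1(r)=r^{c},\qquad\omega_2(r)=e^{-c\sqrt{|\log r|}},\qquad\omega_k(r)=|\log r|^{-2/(k-2)}\quad(k\ge3).$$

**Theorem 2.** Let $1\le k\le n-1$ and $\bar x\in\Sigma^k$. There are $C,c>0$ such that, for all $x_0\in\Sigma^k$ near $\bar x$ and all small $r$,
$$\operatorname{avg}_{B_r(x_0)}|\nabla U-A(x_0)|^2+\int_0^r\frac{|K\cap B_s(x_0)|}{s^{n}}\frac{ds}s\le C\omega_k(r).\tag{1.1}$$
Near $\bar x$, the set $\Sigma^k$ lies in an $(n-k)$-dimensional manifold of class $C^{1,\omega_k}$. For $k=1$, the Hölder exponent $c$ depends only on $n,m,\alpha$.

**Theorem 3.** Let $2\le k\le n-1$ and $m\ge k+1$. There is a minimizer near $0$, with $Q\equiv1$ and $0\in\Sigma^k$, such that for small $r$ both
$$\int_0^r\frac{|K\cap B_s|}{s^n}\frac{ds}s\qquad\text{and}\qquad \operatorname{avg}_{B_r}|\nabla U-A(0)|$$
are at least $c|\log r|^{-2/(k-2)}$ if $k\ge3$, and at least $e^{-C\sqrt{|\log r|}}$ if $k=2$.

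Thus the bound on the integral in (1.1) is optimal for $k\geq2$, up to the constants. We do not claim that the regularity of the manifolds is optimal.

Theorem 1(a) and the inequality in 1(c) are known for constant $Q$, and are proved here for completeness. The rest is new.

Gradients of solutions of the classical and no-sign obstacle problems are minimizers (Lemma 7.1). So Theorem 1 also extends the uniqueness and structure theorems for those problems [C, CSV, CFL]. As far as I know, the rates $\omega_k$, $k\ge2$, are new even in that special case.

**Method.** Inner and outer variations show that $AA^TA$, where $A$ is the mean gradient, changes between consecutive scales only by the *square* of the distance to linear maps. These squares are summable, which gives uniqueness. The rates come from the fact that the singular values of $A$ almost decrease as the scale shrinks, while their sum stays close to $Q$ unless $U$ is harmonic.

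## 2. Preliminaries

Minimizers are locally Lipschitz; this needs only an upper bound on $Q$ [BMPV, MTV, DHN]. We work near a compact subset of $\Omega$ and at radii $r\le r_0$, with $r_0$ small. Unless stated otherwise, $C$ and $c$ depend only on $n,m,\alpha$, the local Lipschitz constant $L$, and local bounds for $Q$, $1/Q$ and $[Q]_\alpha$.

Write $B=B_1(0)$. Given $x_0$, set
$$q=Q(x_0),\quad U_r(x)=U_{x_0,r}(x)=\frac{U(x_0+rx)}r,\quad K_r=\{U_r=0\},\quad d(r)=|K_r\cap B|.$$
With $J_q(V)=\int_B(|\nabla V|^2+q^2\chi_{\{V\ne0\}})$, we have
$$J_q(U_r)\le J_q(V)+Cr^\alpha\qquad\text{if }V-U_r\in H^1_0(B).\tag{2.1}$$
Comparison with the harmonic replacement $h$ of $U$ in a ball $B'$ gives
$$\int_{B'}|\nabla(U-h)|^2\le(\sup_{B'}Q)^2\,|K\cap B'|.\tag{2.2}$$

The map $U$ is harmonic outside $K$, and $\nabla U=0$ a.e. on $K$. The functions $|U|$ and $(\xi\cdot U)^\pm$, $\xi\in\mathbb R^m$, are subharmonic. For Lipschitz $\psi$ with compact support,
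$$\int\nabla u_a\cdot\nabla(\psi u_b)=0\qquad\text{for all }a,b.\tag{2.3}$$
To see this, test with $\psi(|u_b|-t)^+\operatorname{sgn}u_b$ and let $t\downarrow0$.

**Compactness.** Let $K\ni x_j\to x_0$ and $r_j\to0$. A subsequence of $V_j=U_{x_j,r_j}$ converges locally uniformly to a minimizer $V$ in $\mathbb R^n$ with constant coefficient $q$. Moreover $\nabla V_j\to\nabla V$ in $L^2_{loc}$ and $\chi_{\{V_j\ne0\}}\to\chi_{\{V\neq0\}}$ in $L^1_{loc}$.

This is standard [CSY, MTV]. Gluing a competitor for $V$ to $V_j$ in a thin annulus bounds the upper limit of the energies by the energy of that competitor, and both terms of the energy are lower semicontinuous.

**The Weiss formula** [W, CSY]. For any centre $x_0\in\Omega$, let $W(x_0,r)=J_q(U_r)-\int_{\partial B}|U_r|^2$. If $\hat U_r$ is the one-homogeneous extension of $U_r|_{\partial B}$, differentiation gives
$$r\,\partial_rW=n\big(J_q(\hat U_r)-J_q(U_r)\big)+\int_{\partial B}|\partial_\nu U_r-U_r|^2 .$$
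By (2.1), $W+Cr^\alpha$ is nondecreasing, and every blow-up $V$ at $x_0\in K$ is one-homogeneous. By (2.3), $W(x_0,0+)=q^2|\{V\ne0\}\cap B|$.

Hence $W(x_0,0+)\le q^2|B|$ on $K$, with equality exactly on $\Sigma$. By upper semicontinuity, $\Sigma$ is closed. At points of $\Sigma$, blow-ups are harmonic by (2.2), so they are nonzero linear maps.

**Lemma 2.1** (cf. [MTV]). Let $V$ be a one-homogeneous minimizer with constant coefficient $q$, and suppose $V$ is not linear. Then $V=\xi f$ with $|\xi|=1$ and $f\ge0$. If moreover $V$ is harmonic and not identically zero in $\{x\cdot e>0\}$, where $|e|=1$, then $f=q(x\cdot e)^+$.

*Proof.* A nonzero function $(\xi\cdot V)^\pm$ has Rayleigh quotient $n-1$ on the sphere. By the Faber–Krahn inequality, it is positive on at least half of the sphere. If some $\xi\cdot V$ changed sign, then $\{V=0\}$ would be null, and $V$ would be linear by (2.2). So no $\xi\cdot V$ changes sign, and $V$ takes values in a ray.

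For the second claim, Green's identity for $f$ and $x\cdot e$ on the hemisphere shows that $f$ has zero integral over the equator. So $f$ vanishes there, and $f=a\,x\cdot e$ in the half-space, with $a>0$. If $f\not\equiv0$ in the opposite half-space, Faber–Krahn again makes $\{V=0\}$ null. So $f=a(x\cdot e)^+$, and the free boundary condition gives $a=q$. ∎

## 3. The threshold $\|A\|_*=Q$

**Lemma 3.1** [SV2]. If $A\neq0$ and $Ax$ is a minimizer in $\mathbb R^n$ with constant coefficient $q$, then $\|A\|_*\ge q$.

*Proof.* Rotate so that $A$ is diagonal with entries $\sigma_i$. Let $t_1,\dots,t_n>0$ have sum $1$. It is classical that there is an ellipsoid $\mathcal E$ whose Newtonian potential $N$, normalized by $\Delta N=\chi_{\mathcal E}$, satisfies $\partial_iN=t_ix_i$ in $\mathcal E$ [DF, SV2].

Put $w_i=\sigma_it_i^{-1}\partial_iN=O(|x|^{1-n})$. Compare $Ax$ with $Ax-w$, cutting off $w$ at a radius tending to infinity. The competitor vanishes on $\mathcal E$, so
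$$q^2|\mathcal E|\le\int|\nabla w|^2=\sum\frac{\sigma_i^2}{t_i^2}\int\partial_{ii}N\,\Delta N=|\mathcal E|\sum\frac{\sigma_i^2}{t_i}.$$
Now let $t_i\to\sigma_i/\|A\|_*$. ∎

The next proof uses a volume decay iteration in the spirit of [ALS, DHN], but works down to the exact threshold.

**Lemma 3.2.** Let $B_\rho(x_0)\Subset\Omega$, $\bar q=\sup_{B_\rho(x_0)}Q$ and $0<\delta\le1$. There is $c_n>0$ such that, if
$$\|A\|_*\ge(1+\delta)\bar q\quad\text{and}\quad\operatorname{avg}_{B_\rho(x_0)}|\nabla U-A|^2\le c_n\delta^{n+4}\bar q^{\,2},$$
then $U$ is harmonic in $B_{\rho/2}(x_0)$.

*Proof.* Normalize $x_0=0$, $\rho=2$, $\bar q=1$. Choose $R$ of operator norm at most $1$ with $R:A=\|A\|_*$. For $w\in H_0^1$,
$$\int(R:\nabla w)^2=\int(\operatorname{div}R^Tw)^2\le\int|\nabla w|^2.\tag{3.1}$$
Fix $y\in B$. Let $\eta=\delta/(4n+8)$, let $B^j$ be the ball of radius $(1-\eta)^j$ about $y$, and put
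$$a_j^2=\operatorname{avg}_{B^j}|\nabla U-A|^2,\qquad b_j^2=|K\cap B^j|/|B^j|.$$
Since $|A|\ge n^{-1/2}$, we have $b_0\le\sqrt n\,a_0$.

Let $h$ be the harmonic replacement in $B^j$. The subharmonic function $|\nabla h-A|^2$ has mean at most $a_j^2$ on $B^j$, hence also on $B^{j+1}$. With (2.2), this gives
$$a_{j+1}\le a_j+2b_j,\qquad\sup_{B^{j+1}}|\nabla h-A|\le\eta^{-n/2}a_j.$$
Suppose $\sqrt n\,\eta^{-n/2}a_j\le\delta/2$. Then $R:\nabla h\ge1+\delta/2$ in $B^{j+1}$. By (3.1) for $U-h$, and by (2.2),
$$(1+\delta/2)^2|K\cap B^{j+1}|\le|K\cap B^j|.$$
As $(1+\delta/2)^{-2}\le1-\delta/2\le(1-\eta)^{n+2}$, we get $b_{j+1}\le(1-\eta)b_j$.

If $c_n$ is small, induction now gives $b_j\le(1-\eta)^jb_0$ and $a_j\le a_0+2b_0/\eta$ for all $j$, and the supposition holds at each step. So $K$ has density zero at every $y\in B$. Hence $|K\cap B|=0$, and (2.2) finishes the proof. ∎

Let $\Gamma\subset K$ be the closed set of points near which $U$ is not harmonic. The following lemma adapts the gradient bound of [AC].

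**Lemma 3.3.** For $y_0\in\Gamma$,
$$\limsup_{y\to y_0,\ y\notin\Gamma}\|\nabla U(y)\|_*\le Q(y_0).$$
Consequently, if $R$ has operator norm at most $1$ and $\lambda>\sup_{B'}Q$, then $(R:\nabla U-\lambda)^+$ agrees a.e. in the ball $B'$ with a locally Lipschitz subharmonic function.

*Proof.* Suppose the upper limit is $\ell>q=Q(y_0)$, attained along $y_j$. Let $z_j\in\Gamma$ be nearest to $y_j$, and put $r_j=|y_j-z_j|$. Along a subsequence, $U_{z_j,r_j}\to V$ and $(y_j-z_j)/r_j\to e$.

In $B_1(e)$ the map $V$ is harmonic and $\|\nabla V\|_*\le\ell$, with equality at $e$. Choose $R_0$ of operator norm at most $1$ with $R_0:\nabla V(e)=\ell$. By the strong maximum principle, $R_0:\nabla V\equiv\ell$ in $B_1(e)$. So a blow-up $V_0$ of $V$ at $0$ is harmonic in $\{x\cdot e>0\}$, with $R_0:\nabla V_0=\ell$ there.

Since $\ell>q$, Lemma 2.1 forces $V_0=Ax$, with $\|A\|_*\ge\ell$. By strong convergence, Lemma 3.2 applies in $B_{\rho r_j}(z_j)$ for a suitable small $\rho$ and large $j$. This contradicts $z_j\in\Gamma$.

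For the last claim, define the function to be zero on $\Gamma$. It then vanishes near $\Gamma\cap B'$, and elsewhere it is the positive part of a harmonic function. ∎

## 4. Uniqueness of the blow-up

In Sections 4–6 we take $x_0\in\Sigma$. Define
$$A_r=\operatorname{avg}_B\nabla U_r,\qquad w_r=U_r-A_rx,\qquad Z_r=A_r^Tw_r,$$
$$E(r)=\int_B|\nabla w_r|^2+r^{\alpha/2},\qquad\varepsilon(r)=\min_{b\in\mathbb R^n}\|Z_r-b\|_{L^1(B)}.$$
We have $\int_{\partial B}w_r\otimes x=\int_B\nabla w_r=0$. So for $\xi\in\mathbb R^m$,
$$\begin{aligned}\int_B|\nabla(\xi\cdot U_r)|^2&=|B||A_r^T\xi|^2+\int_B|\nabla(\xi\cdot w_r)|^2,\\ \int_{\partial B}(\xi\cdot U_r)^2&=|B||A_r^T\xi|^2+\int_{\partial B}(\xi\cdot w_r)^2.\end{aligned}\tag{4.1}$$
The inequality $W(x_0,r)\ge q^2|B|-Cr^\alpha$ therefore reads
$$\int_B|\nabla U_r|^2-\int_{\partial B}|U_r|^2=\int_B|\nabla w_r|^2-\int_{\partial B}|w_r|^2\ge q^2d(r)-Cr^\alpha.\tag{4.2}$$
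In particular,
$$\|w_r\|_{H^1(B)}^2+\int_{\partial B}|w_r|^2+d(r)\le CE(r).\tag{4.3}$$

**Lemma 4.1.** For every Lipschitz $Y:\bar B\to\mathbb R^n$ vanishing on $\partial B$,
$$\Big|\int_B\nabla Z_r:\nabla Y\Big|\le CE(r)\|\nabla Y\|_\infty.\tag{4.4}$$
For $0<\theta<1$, the increment $D=A_{\theta r}-A_r$ satisfies
$$|A_r^TD|+|DA_r^T|+|D|^2\le C_\theta E(r).\tag{4.5}$$

*Proof.* Let $\|\nabla Y\|_\infty\le1$ and $|t|\le1/2$. The competitor $U_r\circ(\mathrm{id}+tY)^{-1}$ has energy
$$j(t)=\int_B\big(|\nabla U_r(I+t\nabla Y)^{-1}|^2+q^2\chi_{\{U_r\ne0\}}\big)\det(I+t\nabla Y),$$
and $|j''|\le C$. Taking $t=\pm r^{\alpha/2}$ in (2.1) gives $|j'(0)|\le Cr^{\alpha/2}$, where
$$j'(0)=\int_B\big(|\nabla U_r|^2+q^2-q^2\chi_{K_r}\big)\operatorname{div}Y-2\nabla U_r:(\nabla U_r\nabla Y).$$
Insert $\nabla U_r=A_r+\nabla w_r$. The terms with constant coefficients integrate to zero. The terms quadratic in $\nabla w_r$, and the term with $\chi_{K_r}$, are $O(E)$ by (4.3). What remains is
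$$2\int_B(A_r:\nabla w_r)\operatorname{div}Y-A_r:(\nabla w_r\nabla Y)-(A_r^T\nabla w_r):\nabla Y.$$
The first two terms cancel, because $\int\partial_jf\,\partial_lY_l=\int\partial_lf\,\partial_jY_l$ for $f\in H^1(B)$. This proves (4.4).

Let $\psi=\min(\theta^{-n},|x|^{-n})-1$. The function $\psi x_i$ is harmonic in $B_\theta$ and in $B\setminus\bar B_\theta$. Integration by parts gives, for $f\in H^1(B)$,
$$\int_B\nabla f\cdot\nabla(\psi x_i)=n|B|\big(\operatorname{avg}_{B_\theta}\partial_if-\operatorname{avg}_B\partial_if\big).\tag{4.6}$$
Thus (4.4) with $Y=\psi x_ie_l$ bounds $A_r^TD$. Next, (2.3) and (4.3) give
$$\int_B\nabla(w_r)_a\cdot\nabla\big(\psi(A_rx)_b\big)=-\int_B\nabla(w_r)_a\cdot\nabla\big(\psi(w_r)_b\big)=O(E).$$
By (4.6), the left side is $n|B|(DA_r^T)_{ab}$. Finally, $D=\operatorname{avg}_{B_\theta}\nabla w_r$, so $|D|^2\le C_\theta E$. ∎

**Lemma 4.2.** There are constants $\theta\in(0,1/16)$ and $\kappa,C_2>0$ such that $\mu=E+\kappa\varepsilon$ satisfies
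$$\mu(\theta r)\le\tfrac14\mu(r)+C_2|K_r\cap B_{1/8}|.\tag{4.7}$$

*Proof.* Let $h$ be the harmonic replacement of $U_r$ in $B_{1/8}$. By (2.2) and interior estimates for $h-A_rx$,
$$\int_B|\nabla w_{\theta r}|^2\le\theta^{-n}\int_{B_\theta}|\nabla U_r-\nabla h(0)|^2\le C_n\theta^2\int_B|\nabla w_r|^2+C_\theta|K_r\cap B_{1/8}|.$$
So for small $\theta$,
$$E(\theta r)\le\tfrac18E(r)+C_\theta|K_r\cap B_{1/8}|.$$

Let $Z'$ be the harmonic replacement of $Z_r$ in $B$, and put $Z''=Z_r-Z'$. Solve $-\Delta Y=Z''/|Z''|$ (with right side zero where $Z''=0$) and $Y=0$ on $\partial B$. Then $\|\nabla Y\|_\infty\le C_n$, and (4.4) gives $\|Z''\|_{L^1}\le CE(r)$. Also $\nabla Z'(0)=\operatorname{avg}_B\nabla Z_r=0$, so
$$\sup_{B_\theta}|Z'-Z'(0)|\le C_n\theta^2\big(\varepsilon(r)+CE(r)\big).$$
With $D$ as in (4.5),
$$Z_{\theta r}(x)=\theta^{-1}Z_r(\theta x)-A_r^TDx+D^Tw_{\theta r}(x).$$
By (4.5) and (4.3), the last two terms have $L^1$ norm at most $C_\theta E(r)$. Hence $\varepsilon(\theta r)\le C_n\theta\varepsilon(r)+C_\theta E(r)$.

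Fix $\theta$ so small that this reads $\varepsilon(\theta r)\le\frac14\varepsilon(r)+C_1E(r)$, and take $\kappa=1/(8C_1)$. ∎

Define
$$T(r)=\sum_{i\ge0}\mu(\theta^ir).$$
Since $d(s)\le\theta^{-n}d(r)$ for $\theta r\le s\le r$, (4.3) gives
$$\int_0^rd(s)\frac{ds}s\le CT(r).\tag{4.8}$$

**Proposition 4.3.** The sum $T(r)$ is finite, and $A=A(x_0)=\lim_{r\to0}A_r$ exists. Thus $Ax$ is the only blow-up at $x_0$. Moreover,
$$|A_r^TA_r-A^TA|+|A_rA_r^T-AA^T|+|A_rA_r^TA_r-AA^TA|+|A_r-A|^3\le CT(r),\tag{4.9}$$
$$T(r)\le C\mu(r)+C\big(|A_r|^2-|A|^2\big)^+.\tag{4.10}$$

*Proof.* The function $H(r)=\int_{\partial B}|U_r|^2$ is bounded. By (2.3) and (4.2), for a.e. $r$,
$$rH'(r)=2\Big(\int_B|\nabla U_r|^2-H(r)\Big)\ge2q^2d(r)-Cr^\alpha.$$
Sum (4.7) over the scales $\theta^ir$, using $|K_\rho\cap B_{1/8}|\le d(s)$ for $\rho/2\le s\le\rho$. This gives
$$T(r)\le C\mu(r)+C\int_0^rd(s)\frac{ds}s\le C\mu(r)+C\big(H(r)-H(0+)\big)^+<\infty.\tag{4.11}$$

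By (4.5), each of $A_r^TA_r$, $A_rA_r^T$ and $A_rA_r^TA_r$ changes by at most $CE(r)$ when $r$ is replaced by $\theta r$. For the third, the increment is
$$(DA_r^T)A_r+(A_rD^T)A_r+A_r(A_r^TD)+O(|D|^2).$$

We claim that any two $m\times n$ matrices satisfy
$$|M-N|^3\le C|MM^TM-NN^TN|.$$
Let $S,S'$ be symmetric, with orthonormal eigenvectors $e_i,e_j'$ and eigenvalues $\lambda_i,\lambda_j'$. By Jensen's inequality,
$$|S^3-S'^3|^2=\sum(\lambda_i^3-\lambda_j'^3)^2(e_i\cdot e'_j)^2\ge\tfrac1{16}\sum(\lambda_i-\lambda'_j)^6(e_i\cdot e_j')^2\ge c|S-S'|^6.$$
The claim follows on taking $S=\begin{pmatrix}0&M\\M^T&0\end{pmatrix}$ and the analogous $S'$ for $N$.

So $A_{\theta^ir}$ is a Cauchy sequence, and its limit $A$ satisfies (4.9). For $\theta\le s\le1$ we have $|A_{s\theta^ir}-A_{\theta^ir}|^2\le CE(\theta^ir)\to0$. Hence $A_\rho\to A$ as $\rho\to0$.

Finally, $H(0+)=|B||A|^2$, and $H(r)\le|B||A_r|^2+CE(r)$ by (4.1) and (4.3). So (4.11) gives (4.10). ∎

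In [DESV], the Alt–Caffarelli–Friedman formula was used to show that $AA^T$ is the same for all blow-ups. We need a quantitative version.

**Lemma 4.4.** For every $i$, $\ \sigma_i(A)^2\le\sigma_i(A_r)^2+CE(r)$.

*Proof.* Let $|\xi|=1$ and $f=\xi\cdot U_r$, and set
$$I_\pm(s)=s^{-2}\int_{B_s}|\nabla f^\pm|^2|x|^{2-n}.$$
The functions $f^\pm$ are subharmonic and $f(0)=0$, so $I_+I_-$ is nondecreasing [ACF]. As $s\to0$, both factors tend to $\frac n4|B||A^T\xi|^2$. Hence
$$\frac n2|B||A^T\xi|^2\le I_+(1)+I_-(1)=\int_B|\nabla f|^2+\frac{n-2}2\int_{\partial B}f^2\le\frac n2|B||A_r^T\xi|^2+CE(r).$$
The equality is (2.3) with truncations of $\psi=(|x|^{2-n}-1)^+$. The last step uses (4.1) and (4.3). So $AA^T\le A_rA_r^T+CE(r)I$, and the min–max principle finishes the proof. ∎

## 5. Proof of Theorem 1(b), (c), (d)

Part (c) follows from Lemmas 3.1 and 3.2.

Put $\gamma=1/(n+4)$. We claim that
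$$T(r)\le C\mu(r)^\gamma.\tag{5.1}$$
If $U$ is harmonic in $B_{r/2}(x_0)$, then $|A-A_r|=|\nabla w_r(0)|\le CE^{1/2}$, and (4.10) gives the claim.

Otherwise, apply Lemma 3.2 to $A_r$ with $\delta=CE^\gamma$. Together with Lemma 3.1, it gives
$$\|A_r\|_*\le q+CE^\gamma\le\|A\|_*+CE^\gamma.$$
(If $\delta>1$, this follows from the Lipschitz bound.) By Lemma 4.4, every difference $\sigma_i(A_r)-\sigma_i(A)$ is at least $-CE^{1/2}$. So every such difference is at most $CE^\gamma$, and (4.10) again gives (5.1).

Fix $r_1\in[\theta r_0,r_0]$ and put $T_j=T(\theta^jr_1)$. By convexity of $t^{1-p}$, for $p>1$,
$$T_j-T_{j+1}\ge cT_j^p\quad\Longrightarrow\quad T_{j+1}^{1-p}-T_j^{1-p}\ge c(p-1).\tag{5.2}$$
By (5.1), this applies with $p=n+4$. So, locally uniformly in $x_0\in\Sigma$,
$$T(r)\le C|\log r|^{-1/(n+3)}.\tag{5.3}$$

By (4.3) and (4.9), $\|U_r-Ax\|_{L^2(B)}\le CT(r)^{1/3}$. Functions $\varphi$ with bounded Lipschitz norm satisfy
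$$\|\varphi\|_{L^\infty(B)}\le C\|\varphi\|_{L^2(B)}^{2/(n+2)}.\tag{5.4}$$
This proves the first estimate in (b), with $\beta=2/(3(n+2)(n+3))$. The second follows by comparing the expansions at $x_0$ and $y_0$ on the ball $B_{|x_0-y_0|}(x_0)$.

We use Whitney's extension theorem with a concave modulus $\omega$ [St, Ch. VI] in the following form. Let $X$ be compact, and let a matrix field $G$ on $X$ satisfy
$$|G(y)(z-y)|\le C|z-y|\,\omega(|z-y|),\qquad|G(z)-G(y)|\le C\omega(|z-y|).\tag{5.5}$$
Then there is $\Psi\in C^{1,\omega}(\mathbb R^n)$ with $\Psi=0$ and $\nabla\Psi=G$ on $X$. If $G(x_0)$ has rank $k$, compose $\Psi$ with the projection onto the range of $G(x_0)$. By the implicit function theorem, near $x_0$ the set $X$ lies in an $(n-k)$-dimensional $C^{1,\omega}$ manifold.

By (b), this applies to $X=\Sigma\cap\bar B_\rho(x_0)$ for small $\rho$, with $G=A$ and $\omega=|\log r|^{-\beta}$. This proves (d). ∎

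## 6. Proof of Theorem 2

Let $x_0\in\Sigma^k$ be near $\bar x$, and let $r\le r_0$. By Section 5, we may assume that $T(r)$ is uniformly as small as we wish, and that $\sigma_k(A_r)\ge c_0:=\sigma_k(A(\bar x))/2$. Constants may now also depend on $c_0$. For small $t>0$, define
$$\Phi_1(t)=t,\qquad\Phi_2(t)=t\log(1/t),\qquad\Phi_k(t)=t^{2/k}\quad(k\ge3).$$

Write $x=(x',x'')\in\mathbb R^k\times\mathbb R^{n-k}$, and let $B_s'$ and $B_s''$ denote balls in the two factors. If $\varphi\in H^1(B'_{1/8})$ equals a constant $\lambda$ on a set of measure at least $t$, then
$$\|\varphi\|^2_{H^1(B'_{1/8})}\ge c\lambda^2\,t/\Phi_k(t).\tag{6.1}$$
For $k\ne2$ this is the Sobolev embedding. For $k=2$, use $\|\varphi\|_{L^p}^2\le Cp\|\varphi\|^2_{H^1}$ with $p=2\log(1/t)$.

**Proposition 6.1.** $\ T(r)\le C\Phi_k(\mu(r))$.

*Proof.* Put $\tau=1/(4C_2)$, and call $r$ *thick* if $|K_r\cap B_{1/8}|\ge\tau\mu(r)$. If $r$ is not thick, then $\mu(\theta r)\le\mu(r)/2$ by (4.7). Summing this geometric decay up to the first thick scale, if there is one, reduces the claim to thick $r$.

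So let $r$ be thick, and write $\mu=\mu(r)$. Rotate the domain and target so that $A_r$ is diagonal with entries $\sigma_i=\sigma_i(A_r)$. Let $w'$ consist of the first $k$ components of $w_r$, and put
$$s=\sum_{i\le k}\sigma_i,\qquad P=\sum_{i\le k}\partial_i(U_r)_i=s+\operatorname{div}_{x'}w'.$$
Since $A$ has rank $k$, Lemmas 4.4 and 3.1 give
$$\sigma_i\ge\sigma_i(A)-C\mu\quad(i\le k),\qquad\sum_{i\le k}\sigma_i(A)\ge q.\tag{6.2}$$
Choose $q'=q+Cr^\alpha>\sup_{B_r(x_0)}Q$. By (6.2), $q'\le s+C\mu$.

*Step 1: an upper bound for $P$.* Let $p=1/(n+2)$. On $K_r$ we have $c_0|x'|\le|A_rx|=|w_r|$. So by (5.4),
$$K_r\cap B\subset\{|x'|\le\rho\},\qquad\rho=C\mu^p\le1/16.$$
Since $(Z_r)_i=\sigma_i(w_r)_i$ for $i\le k$, there is $b\in\mathbb R^k$ with $\|w'-b\|_{L^1(B)}\le C\mu$. If $x\in B_{3/4}$ and $|x'|\ge2\rho$, then $w'$ is harmonic in $B_{|x'|/4}(x)$. Hence
$$|w'(x)-b|+|x'||\nabla w'(x)|\le C\mu|x'|^{-n}.\tag{6.3}$$
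As $P$ is bounded and $(n+1)p<1$,
$$\int_{B_{3/4}}|P-s|^p\le C\rho^k+C\mu^p\int_B|x'|^{-(n+1)p}\le C\mu^p.$$

By Lemma 3.3, $(P-\max(s,q'))^+$ is subharmonic in $B$. The local $L^p$–$L^\infty$ estimate for nonnegative subharmonic functions holds for every $p>0$. It gives
$$P\le M:=\max(s,q')+C\mu\quad\text{a.e. in }B_{1/2}.$$
Note that $q'<M$ and $s\le M\le s+C\mu$.

*Step 2: the slices of $K_r$.* For a.e. $x''\in B''_{1/4}$, the divergence theorem in $x'$ and (6.3) give
$$\int_{B'_{1/4}}(M-P)\,dx'=(M-s)|B'_{1/4}|-\int_{\partial B'_{1/4}}(w'-b)\cdot\nu\le C\mu.\tag{6.4}$$
The integrand is nonnegative, and equals $M\ge q$ a.e. on $K_r$. So the slice $K(x'')=\{x'\in B'_{1/8}:(x',x'')\in K_r\}$ has measure at most $C\mu$. Since $r$ is thick, Fubini's theorem shows that
$$X=\{x''\in B''_{1/8}:|K(x'')|\ge\tau\mu/2\}$$
has measure at least $c>0$.

*Step 3: the large singular values.* By Lemma 3.3, the function
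$$g=1-\frac{(P-q')^+}{M-q'}$$
is superharmonic. In $B_{1/2}$ it satisfies $0\le g\le1$ and $g\le(M-P)/(M-q')$, and $g=1$ a.e. on $K_r$.

Take a smooth cutoff $\zeta\geq0$ supported in $\mathcal C=B'_{1/4}\times B''_{1/4}$ and equal to $1$ on $\mathcal C'=B'_{1/8}\times B''_{1/8}$. Testing superharmonicity with $\zeta(1-g)$ gives
$$\int\zeta|\nabla g|^2\le-\int(g-g^2/2)\Delta\zeta\le C\int_{\mathcal C}g.$$
By (6.1) on the slices over $X$, and by (6.4),
$$\frac{c\mu}{\Phi_k(\mu)}\le\|g\|^2_{H^1(\mathcal C')}\le C\int_{\mathcal C}g\le\frac{C\mu}{M-q'}.$$
Hence $s-q\le C\Phi_k(\mu)$. With (6.2), this gives $\sigma_i\le\sigma_i(A)+C\Phi_k(\mu)$ for $i\le k$.

*Step 4: the small singular values.* Let $k<i\le\min(m,n)$. On $K(x'')$, the function $(w_r)_i$ equals the constant $-\sigma_ix_i$. By (6.1) and (4.3),
$$\frac{c\mu}{\Phi_k(\mu)}\,\sigma_i^2\int_Xx_i^2\,dx''\le\|w_r\|^2_{H^1(B)}\le C\mu.$$
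Since $|X|\ge c$, the integral over $X$ is bounded below. So $\sigma_i^2\le C\Phi_k(\mu)$.

Steps 3 and 4 give $|A_r|^2-|A|^2\le C\Phi_k(\mu)$. Now apply (4.10). ∎

**The rates.** Proposition 6.1 says that $T_j\le C\Phi_k(T_j-T_{j+1})$.

* If $k=1$, then $T_{j+1}\le(1-c)T_j$.
* If $k=2$, then $T_j-T_{j+1}\ge cT_j/\log(1/T_j)$. So $\log^2(1/T_j)$ increases by at least $2c$ at each step.
* If $k\ge3$, then (5.2) applies with $p=k/2$.

In all cases,
$$T(r)\le C\omega_k(r).\tag{6.5}$$

We check the dependence of the exponent when $k=1$. If $\bar x\notin\Gamma$, then $U$ is smooth near $\bar x$ and $T(r)=O(r^{\alpha/2})$. If $\bar x\in\Gamma$, replace $U$ by $U_{\bar x,\rho}/Q(\bar x)$ with $\rho$ small. By Lemma 3.3 and Theorem 1(c), we then have $L\le2$, $c_0=\frac12$, $\frac12\le Q\le2$ and $[Q]_\alpha\le1$. So the exponent depends only on $n,m,\alpha$.

**Proof of (1.1).** By (4.9), both $(A_r-A)A^TA$ and $AA^T(A_r-A)$ are $O(T)$, and $|A_rv|^2\le CT|v|^2$ for $v\in\ker A$. The nonzero singular values of $A$ are at least $c_0$. Hence
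$$|A_r-A|^2+|A^T(A_r-A)|\le CT(r).\tag{6.6}$$
Together with (4.8) and (6.5), this proves (1.1).

**The manifold.** Write $\omega=\omega_k$ and $\ell_y(x)=A(y)(x-y)$. We have
$$A^T(U_r-Ax)=Z_r+(A-A_r)^Tw_r+A^T(A_r-A)x.$$
By (4.3), (6.5) and (6.6), the function $A(x_0)^T(U-\ell_{x_0})$ therefore has mean oscillation at most $Cr\omega(r)$ on $B_r(x_0)$. It is continuous and vanishes at $x_0$. Summing over dyadic radii gives the first of the bounds
$$\operatorname{avg}_{B_r(x_0)}|A(x_0)^T(U-\ell_{x_0})|\le Cr\omega(r),\qquad\operatorname{avg}_{B_r(x_0)}|U-\ell_{x_0}|\le Cr\omega(r)^{1/2}.$$
The second follows from (4.3) and (6.6).

Let $y,z\in\Sigma^k$ be near $\bar x$, and put $r=|y-z|$. By (1.1), $|A(y)-A(z)|^2\le C\omega(r)$. So the affine map
$$A(y)^T(\ell_z-\ell_y)=A(y)^T(U-\ell_y)-A(z)^T(U-\ell_z)+(A(z)-A(y))^T(U-\ell_z)$$
has mean modulus at most $Cr\omega(r)$ on $B_r(z)$. Its value at $z$ and its gradient thus satisfy
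$$|A(y)^TA(y)(z-y)|\le Cr\omega(r),\qquad|A(y)^T(A(z)-A(y))|\le C\omega(r).$$
Hence $G=A^TA$ satisfies (5.5) on $\Sigma^k\cap\bar B_\rho(\bar x)$. For small $\rho$ this set is compact, because $A$ is continuous and has rank at least $k$ on $\Sigma$ near $\bar x$. Whitney's theorem completes the proof. ∎

## 7. Proof of Theorem 3

A connection with the obstacle problem was observed for ellipsoids in [SV2]. It holds in general.

**Lemma 7.1.** If $v\in W^{2,2}_{loc}$ and $\Delta v=\chi_{\{\nabla v\ne0\}}$ a.e., then $U=\nabla v$ is a minimizer with $Q\equiv1$. This applies to solutions of $\Delta v=\chi_{\{v\neq0\}}$.

*Proof.* Let $V=U+\varphi$ with $\varphi\in H_0^1$ of a ball. We have $\int D^2v:\nabla\varphi=\int\Delta v\operatorname{div}\varphi$ and $\int|\nabla\varphi|^2\ge\int(\operatorname{div}\varphi)^2$. So
$$\int|\nabla V|^2-|\nabla U|^2\ge\int(\operatorname{div}V)^2-(\operatorname{div}U)^2.$$
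Also $(\operatorname{div}V)^2+\chi_{\{V\ne0\}}\ge2\operatorname{div}V$ a.e., with equality for $U$. Since $\int\operatorname{div}V=\int\operatorname{div}U$, minimality follows.

If $\Delta v=\chi_{\{v\ne0\}}$, then $\{v=0\}$ and $\{\nabla v=0\}$ differ by a null set. ∎

It suffices to treat $n=m=k+1$, since we can add dummy variables to $v$ and zero components to $U$. The construction follows the three-dimensional example of Figalli and Serra [FS]. We use the standard theory of the obstacle problem [C].

**Construction.** Write $x=(x',t)\in\mathbb R^k\times\mathbb R$. In the cylinder $\{|x'|<1,|t|<1\}$, let $v_\lambda\ge0$ solve $\Delta v_\lambda=\chi_{\{v_\lambda>0\}}$ with boundary values $\lambda(1-t^2)$, $\lambda\geq0$.

The solution depends only on $|x'|$ and $|t|$, and $v_\lambda\le\lambda(1-t^2)$. Comparison with its reflections in the planes $\{x_1=a\}$ and $\{t=a\}$, $0<a<1$, shows that it is nondecreasing in $|x'|$ and nonincreasing in $|t|$. It is continuous and nondecreasing in $\lambda$, and $v_\lambda(0)>0$ for large $\lambda$.

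Let $v=v_{\lambda_*}$, where $\lambda_*$ is the largest $\lambda$ with $v_\lambda(0)=0$. For $\lambda>\lambda_*$, nondegeneracy gives $\sup_{B_r}v_\lambda\ge r^2/(2n)$, and this passes to $v$. So $0$ is a free boundary point.

Any blow-up of $v$ at $0$ is a half-space solution or a nonnegative quadratic form with Laplacian $1$. Symmetry and monotonicity force it to be $|x'|^2/(2k)$. Thus $0\in\Sigma^k$ for $U=\nabla v$. Moreover
$$\{v=0\}=\{|x'|\le\rho(|t|)\},$$
where $\rho<1$ is nondecreasing and $\rho(t)=o(t)$.

Put $f=-\partial_tv$, so that $\Delta f=\partial_t\chi_K$. On the connected set $\{v>0,t>0\}$, the function $f$ is harmonic, nonnegative and not identically zero. So it is positive there. Define
$$a(r)=\operatorname{avg}_{B_r}\partial_tf=\frac1{|B|r^{n+1}}\int_{\partial B_r}tf>0,\qquad a_j=a(2^{-j}),\qquad d_j=d(2^{-j}).$$
The $(t,t)$ entry of $A(0)$ is zero. Hence $a(r)\le\operatorname{avg}_{B_r}|\nabla U-A(0)|$, and $a_j\to0$. Harnack's inequality along the ray through $e_1+e_n$ gives $a_j\ge cN^{-j}$ for some $N>1$.

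**Two inequalities.** Let $r=2^{-j}$ and $f_r(x)=f(rx)/r$. Formula (4.6) with $\theta=\frac12$ gives
$$n|B|(a_{j+1}-a_j)=\int_{K_r\cap B}\partial_t(t\psi).$$
This is nonpositive, as one sees by integrating along vertical lines. So
$$0\le a_j-a_{j+1}\le Cd_j.\tag{7.1}$$

The function $f_r$ is odd in $t$ and subharmonic for $t>0$. The Poisson formula in the upper half of $B_4$ gives $|f_r|\le Ca_{j-2}$ in $B_3$. Since $|f_r|$ is subharmonic, the Green potential in $B_3$ of its Riesz measure is at most $Ca_{j-2}$.

For $t>0$, this measure is $\partial_t\chi_{K_r}$. With $\varrho=\rho(r-)/r$, it gives mass at least $c\varrho^k$ to the tube $\mathcal T=\{|x'|\le\varrho,\ 0\le t\le1\}$. Therefore
$$\varrho^k\le Ca_{j-2}\operatorname{Cap}(\mathcal T,B_3).$$
The capacity is at most $C\varrho^{k-2}$ for $k\ge3$, and at most $C/\log(1/\varrho)$ for $k=2$. Since $d_j\le C\varrho^k$, we obtain
$$\Phi_k(d_j)\le Ca_{j-2}.\tag{7.2}$$

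**Conclusion.** Since $d_j\to0$ and $k\geq2$, (7.1) and (7.2) give $a_j-a_{j+2}=o(a_{j-2})$. Since $a_j\ge cN^{-j}$, there are arbitrarily large $j$ with $a_{j-2}\le2N^2a_j$. For such a large $j$ we get $a_j\le2a_{j+2}$, and this propagates by induction in steps of two. By monotonicity, $a_{j-2}\le4a_j$ for all large $j$.

Now (7.1) and (7.2) yield
$$a_j-a_{j+1}\le Ca_j^{k/2}\quad(k\ge3),\qquad a_j-a_{j+1}\le\frac{Ca_j}{\log(1/a_j)}\quad(k=2).$$
So $a_j^{1-k/2}$, respectively $\log^2(1/a_j)$, has bounded increments. Thus $a_j\ge cj^{-2/(k-2)}$, respectively $a_j\ge e^{-C\sqrt j}$. Finally, (7.1) gives
$$a_j\le C\sum_{i\ge j}d_i\le C\int_0^{2^{1-j}}d(s)\frac{ds}s.$$
Both lower bounds follow, for general $r$ by comparison with dyadic radii. ∎

## 8. Proof of Theorem 1(a)

Finding a component of constant sign is the strategy of [MTV]. We use the iteration of De Silva and Savin [DS].

**Density of $K$.** Let $x_0\in F\setminus\Sigma$. By the Weiss formula, there is $\eta>0$ such that $W(x,r)\le Q(x)^2|B|-\eta$ for all $x$ near $x_0$ and all small $r$. Constants may now depend on $\eta$.

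Let $h$ be the harmonic replacement of $U_{x,r}$ in $B$, and put $d=|\{U_{x,r}=0\}\cap B|$. Expansion in spherical harmonics gives
$$\int_B|\nabla h|^2-\int_{\partial B}|h|^2\ge-|\partial B||h(0)|^2.$$
Hence $\eta\le C(|h(0)|^2+d)$. By (2.2) and the mean value property, for $0<s<1$,
$$|h(0)|\le|U(x)|/r+Ls+Cs^{-n/2}d^{1/2}.$$
So there is $c_1\in(0,1)$ such that
$$|U(x)|\le c_1r\quad\Longrightarrow\quad|K\cap B_r(x)|\ge c_1|B_r|.\tag{8.1}$$

Replace $U$ by $U_{x_0,\rho}$ with $\rho$ small, so that (8.1) holds for all balls in $B$. Put $\varphi=|U|$. We record two consequences, for balls contained in $B$.

(i) *Let $g\ge0$ be continuous and subharmonic in $B_{Nt/c_1}(x)$, and zero outside $\{0<\varphi<t\}$. Then $g(x)\le(1-c_1)^N\sup g$.*

Indeed, apply the mean value inequality and (8.1) $N$ times, on balls of radius $t/c_1$.

(ii) *There are $C_3$ and $c_2\in(0,1)$ with the following property. If $t/2\le\varphi(x)<t$, there is $y\in B_{C_3t}(x)$ with $\varphi(y)\ge t$ such that $g(x)\ge c_2g(y)$ for every nonnegative harmonic function $g$ on $\{\varphi>0\}\cap B_{C_3t}(x)$.*

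Indeed, fix $N$ with $(1-c_1)^N<\frac14$. Let $G$ be the component of $\{\varphi>t/4\}\cap B_{Nt/c_1}(x)$ that contains $x$. If $\varphi<t$ on $G$, then (i) fails for $(\varphi-t/4)\chi_G$. So $G$ contains a point $y$ with $\varphi(y)\ge t$. The set $G$ is connected, has diameter at most $Ct$, and has distance at least $t/(4L)$ from $K$. Harnack's inequality gives (ii).

**Positivity.** Put $M=2/c_2$, $t_j=2^{-j}\delta$ and $R_j=\frac12+2^{-j-1}$, with $\delta$ small. Let $f$ be a linear combination of the components of $U$. We show that the statement
$$f\ge-M^{-j}\ \text{ in }B_{R_j},\qquad f\ge M^{1-j}\ \text{ in }B_{R_j}\cap\{\varphi\ge t_j\}\tag{8.2}$$
for $j$ implies the same statement for $j+1$.

Note that $R_j-R_{j+1}=t_j/(4\delta)$. For small $\delta$, the first inequality follows from (i), applied to $f^-$ with $N=\lfloor c_1/(4\delta)\rfloor$. For the second, it suffices to consider $x\in B_{R_{j+1}}$ with $t_{j+1}\le\varphi(x)<t_j$. Then (ii), applied to $f+M^{-j}$, gives
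$$f(x)\ge(c_2M-1)M^{-j}=M^{-j}.$$
Thus (8.2) for $j=0$ implies $f\ge0$ in $B_{1/2}$.

A blow-up at $x_0$ is not a nonzero linear map. By Lemma 2.1, it has the form $\xi f_0$ with $|\xi|=1$ and $f_0\ge0$. Given $\epsilon>0$, choose $\rho$ so that $|U-\xi f_0|\le\epsilon$ in $B$.

Take an orthonormal basis $\xi_1,\dots,\xi_m$ of $\mathbb R^m$ with $\xi_i\cdot\xi=m^{-1/2}$. Then $\xi_i\cdot U\ge m^{-1/2}\varphi-2\epsilon$ in $B$. For small $\epsilon$, the function $f=\xi_i\cdot U/(2\epsilon)$ satisfies (8.2) with $j=0$. So $\xi_i\cdot U\ge0$ in $B_{1/2}$ for all $i$, and the theorem of [CSY] applies there. ∎
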